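# Long-range percolation on transitive graphs: continuity, truncation and locality for every kernel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study long-range percolation on an arbitrary transitive graph of superlinear growth, with an arbitrary summable, invariant, irreducible kernel. We prove that there is no infinite cluster at criticality, that every percolating model has a percolating finite-range truncation, and that the critical point and the percolation probability are local. We also bound finite supercritical clusters by the weighted isoperimetric profile. The results are new even on $\mathbb Z^d$.

## 1. Results

Let $G=(V,E)$ be an infinite, connected, locally finite graph with root $o$. A *kernel* is a symmetric function $J\ge0$ on pairs of distinct vertices. Under $P_J$, each pair $xy$ is open independently with probability $1-e^{-J(x,y)}$.

Call $(G,J)$ a *model* if the group $\Gamma$ of automorphisms of $G$ preserving $J$ is transitive, and the pairs with $J>0$ connect $V$. Nothing is assumed about decay, regularity or further symmetry.

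Let $K(S)$ be the union of the clusters meeting $S$, and let $K=K(\{o\})$. Write $J(A,B)=\sum_{x\in A,y\in B}J(x,y)$ and $\|J\|=\sum_yJ(o,y)$. Put
$$\theta(J)=P_J(|K|=\infty),\qquad \beta_c(J)=\inf\{\beta:\theta(\beta J)>0\},$$
$$\Phi_J(n)=\inf\{J(A,V\setminus A):n\le|A|<\infty\}.$$

**Theorem 1 (continuity).** For every model of superlinear growth with $\|J\|<\infty$, we have $\theta(\beta_cJ)=0$.

Write $(G_n,J_n)\to(G,J)$ if, for all $R,\varepsilon>0$ and all large $n$, there is a rooted isomorphism of the $R$-balls under which $|J_n-J|\le\varepsilon$.

**Theorem 2 (truncation and locality).** Let $(G_n,J_n)\to(G,J)$ be models of superlinear growth. Then
$$\liminf\theta(J_n)\ge\theta(J),\qquad \limsup\beta_c(J_n)\le\beta_c(J).$$
If also $\|J_n\|\to\|J\|<\infty$, then $\theta(J_n)\to\theta(J)$ and $\beta_c(J_n)\to\beta_c(J)$. In particular, a percolating model still percolates after all sufficiently long edges are deleted.

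The growth assumption cannot be dropped. Theorem 1 fails on $\mathbb Z$ [AN], and no finite-range model of linear growth percolates.

**Theorem 3 (supercritical sharpness).** For every model with $\|J\|<\infty$ and every $\beta>\beta_c$, there are $C,c>0$ such that $P_{\beta J}(n\le|K|<\infty)\le Ce^{-c\Phi_J(n)}$ for all $n$.

Theorem 2 rests on a criterion that needs no symmetry at all.

**Theorem 4 (finite-size criterion).** Fix $\Delta$, $c_0>0$, $j_0,a\in(0,1]$ and $\eta\in(0,\frac1{10}]$. There is $\delta>0$ such that for every $m$ there are $n_0,C,c>0$ with the following property. Suppose that:

- $G$ has degrees at most $\Delta$, and every finite $A\subset V$ has at least $c_0|A|^a$ boundary edges;
- $J$ has finite row sums, and $J\ge j_0$ on $E$;
- $P_J(|K(B)|<n_0)\le\delta$ for every $G$-connected set $B$ of $m$ vertices.

Then $(1+11\eta)J$ percolates, and $P_{(1+11\eta)J}(n\le|K(\{x\})|<\infty)\le Ce^{-cn^a}$ for all $x$ and $n$.

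### Previous results

Moreno Alonso and Komjáthy [MK] proved continuity, truncation and locality on graphs of polynomial growth of degree $d$, for $J\gtrsim\mathrm{dist}^{-d\alpha}$ with $\alpha<2$.

*Continuity.* On $\mathbb Z^d$ that regime is due to Berger [Be]; see also [H1]. For nearest-neighbour percolation, the Kozma–Nitzan reduction [KN] and the proof of their inequality [L, G] settled $\mathbb Z^d$, and [O] settled all quasi-transitive graphs with $p_c<1$. Extending [A+], Pei [P] treated lattice-symmetric kernels on $\mathbb Z^d$ with $\liminf n^d\sum_{|x|>n}J(0,x)=0$. This left open even the power law $|x|^{-2d}$.

*Truncation and locality.* Supercritical truncation on $\mathbb Z^d$ was known in Berger's regime, for lattice-symmetric kernels that are $O(|x|^{-2d})$ [MS, Bä], and for non-summable kernels [HST]. Easo and Hutchcroft [EH] proved Schramm's conjecture that $p_c$ is local for nearest-neighbour percolation. Section 3 contains a short new proof of their theorem.

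*Sharpness.* The nearest-neighbour case of Theorem 3 is due to Diskin, Easo, Radhakrishnan, Sudakov and Tassion [D+]. For $J\asymp\mathrm{dist}^{-d\alpha}$ one has $\Phi_J(n)\gtrsim n^{\max(2-\alpha,1-1/d)}$. So Theorem 3 matches the lower bound of [MK] at every $\beta>\beta_c$ when $\alpha\ne1+1/d$. For $\alpha>1+1/d$, the upper bound reported in [MK] requires large $\beta$.

## 2. Inputs

We use Harris's inequality and the following results.

**(I1) Gluing** ([L], [G, Theorem 1]; conjectured in [KN]). For independent bond percolation with arbitrary edge probabilities,
$$P(S\leftrightarrow T)\ge P(S\leftrightarrow A)\inf_{a\in A}P(a\leftrightarrow T).$$
The cited statement is for finite graphs and single vertices $S,T$. Wiring and exhaustion give it for sets in countable graphs.

**(I2) Subcritical sharpness** [DT]. In a summable model, $E_{\beta J}|K|<\infty$ for $\beta<\beta_c$, and $\theta(\beta J)\ge1-\beta_c/\beta$ for $\beta>\beta_c$.

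**(I3) Structure theory** ([T], [TT], [LP, Lemma 10.46]). Let $G$ be transitive, with balls $B_r$.

- If its growth is superlinear, every finite $A$ has at least $c|A|^{1/2}$ boundary edges, where $c>0$ depends only on the degree.
- If its growth is not polynomial, then $\log|B_r|/\log r\to\infty$.
- If its growth is polynomial, there is an invariant partition into finite blocks on which $\Gamma$ acts through a finitely generated virtually nilpotent group with finite stabilisers.

**(I4) Uniqueness** (the Burton–Keane argument, see [GKN]). A summable model of polynomial growth has at most one infinite cluster.

**(I5) Two-ghost inequality** [H1, §3]. In a summable model with $\Gamma$ unimodular, a fixed pair with $J>0$ has its endpoints in distinct finite clusters of size at least $n$ with probability $O(n^{-1/2})$. This is locally uniform in $\beta>0$.

One more input is stated in Section 5.

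The pairs with $J>0$ and bounded length form a connected graph, once the bound is large. Replacing $G$ by this graph changes distances by bounded factors. So we always assume $J\ge j_0$ on $E$, with $j_0\in(0,1]$. Write $T^r$ for the $r$-neighbourhood of $T$ in $G$.

**Lemma 2.1.** Restrict a summable model to any vertex set containing $T^r$. For finite $S$,
$$P\big(|K(S)\cap T^r|\ge N|B_r|,\ S\not\leftrightarrow T\big)\le(1-c_r)^N,$$
where $c_r>0$ depends only on $r$ and the model.

*Proof.* Assign each vertex of $T^r$ to its nearest point of $T$, breaking ties by a fixed order. The resulting cells are connected and have at most $|B_r|$ vertices. Explore $K(S)$ breadth first. When a cell is first entered, its internal edges are unexamined. They are all open with probability at least $c_r$, and then $T$ is reached. ∎

## 3. The finite-size criterion

Let $G$ have degrees at most $\Delta$. Let $J$ have finite row sums, with $J\ge j_0$ on $E$. Fix a kernel $J^-\le J$ with row sums at most $M$, where $M\ge1$, and put $\Phi=\Phi_{J^-}$.

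Join every vertex to a ghost $g$ by an edge of weight $h\ge0$. Clusters do not pass through $g$. A cluster is *green* if it is infinite or has an open edge to $g$. Set
$$\delta(\eta)=(\eta j_0/32)^{2/\eta}.$$

The next lemma is a weighted, quantitative form of the argument of [D+]. Its constants do not depend on $h$, which will let us iterate it.

**Lemma 3.1.** Let $\eta\in(0,1]$. Suppose every $G$-connected set of $m$ vertices meets a green cluster with probability at least $1-\delta(\eta)$. Multiply $J$ and $h$ by $1+4\eta$. Then, for all finite $S$ and all $n$,
$$P(|K(S)|\ge n,\ S\text{ meets no green cluster})\le\kappa^{-1}e^{-\kappa\Phi(n)},$$
where $\kappa=(\eta/C)^{Cm^2}$ and $C=C(\Delta,j_0,M)$.

*Proof.* Regard the ghost weights as part of $J$. Write $J_i=(1+i\eta)J$ and $\delta=\delta(\eta)$. Fix a finite $\Lambda\supset S$ and let $R_0=\{g\}\cup(V\setminus\Lambda)$. For disjoint $X\supset S$ and $Y\supset R_0$,
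$$P_{J_4}(K(S)=X)\,P_{J_3}(K(R_0)=Y\text{ off }X)\,e^{\eta J(X,Y)}=P_{J_4}(K(S)=X\text{ off }Y)\,P_{J_3}(K(R_0)=Y).$$
Let $N(X)=J(X,Y)$, where $Y$ is the cluster of $R_0$ off $X$. Summing over $X$ and $Y$ gives
$$\sum_{X\subset\Lambda}P_{J_4}(K(S)=X)\,E_{J_3}e^{\eta N(X)}\le1.\tag{1}$$
Fix $X\subset\Lambda$ with $|X|\ge n$, and put $k=\Phi(n)$. We bound the expectation from below.

*Layers.* Split the $J_3$-configuration into $\omega\sim P_J$ and three independent layers of weight $\eta J$. Call the first of these $\xi$.

The second layer provides marks. For each $x$, fix a tree $T_x\subset G$ with $m$ vertices containing $x$. Each edge lies in at most $\Delta^m$ of these trees. Split its weight into $\Delta^m$ independent copies, so that each tree has its own. Call $x$ *marked* if all copies belonging to $T_x$ are open. Marks are independent and have probability at least $\rho=(\eta j_0/2\Delta^m)^m$.

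Put
$$\varepsilon=\eta j_0/4,\qquad \ell=\lceil2\rho^{-2}\log(2/\varepsilon)\rceil,\qquad t=\lfloor\eta\rho k/(16M\ell)\rfloor.$$
We may assume $t\ge1$. Split the third layer into $t\ell$ independent *trial layers* of equal weight.

*Exploration.* In at most $t$ steps we grow a set $R\supset R_0$ that is connected to $R_0$ off $X$. Put $U=\Lambda\setminus(X\cup R)$. Throughout, $\omega$ inside $U$ and $\xi$ between $U$ and $R$ are unexamined. The set $D$ of vertices whose marks have been inspected has size at most $2t\ell$.

For $x\in U$, let $B_x$ be the component of $x$ in $T_x\cap U$, and let $K_x$ be the $\omega$-cluster of $B_x$ in $U$. For $Z\in\{X,R\}$, say that $x$ has *type $Z$* if $T_x$ has an edge from $B_x$ to $Z$, or if $Ee^{-J(K_x,Z)}\le\sqrt\delta$.

Every $x\in U$ has a type. This is clear if $B_x\ne T_x$. Otherwise Harris's inequality gives
$$Ee^{-J(K_x,X)}\,Ee^{-J(K_x,R)}\le P_J(T_x\not\leftrightarrow X\cup R)\le\delta.$$
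If $x$ has type $X$, then $J(K_x,X)\ge j_0$ except with probability $e\sqrt\delta$. If $y$ is marked and has type $R$, then by Jensen's inequality $K_y$ is joined to $R$, through $T_y$ or $\xi$, except with probability $\delta^{\eta/2}$. These errors sum to at most $\varepsilon/2$.

Let $A$ consist of $X$ and the vertices of type $X$. The pairs $(x,y)\in A\times(V\setminus A)$ have $J^-$-weight at least $k$. Those meeting $D$ have weight at most $k/4$. There are two cases.

1. *The pairs with $x\in X$ and $y\notin D$ have weight at least $k/4$.* We stop. Each such $y$ is connected to $R$ with conditional probability at least $\rho/2$. By the reverse Markov inequality, $N(X)\ge\rho k/16\ge tj_0$ with conditional probability at least $\rho/4$.

2. *Otherwise*, the pairs avoiding $D$ with $x\in A\setminus X$ have weight at least $k/2$ throughout the step. Make up to $\ell$ trials. In each, look for such a pair open in a new trial layer, take the first, and inspect the marks of its endpoints in $U$. With probability at least $\rho^2/2$, we find a pair $xy$ and these marks are present. We then reveal $K_x$ and, if $y\in U$, also $K_y$ and its $\xi$-edges to $R$. With overall probability at least $1-\varepsilon$, these clusters can be added to $R$ and $J(X,R)$ increases by at least $j_0$. If not, we abandon the exploration.

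Hence $P(N(X)\ge tj_0)\ge\frac\rho4(1-\varepsilon)^t$, and so $Ee^{\eta N(X)}\ge\frac\rho4e^{\eta j_0t/2}$. Insert this in (1) and let $\Lambda\uparrow V$. ∎

**Proof of Theorem 4.** Take $J^-=j_01_E$, so that $\Phi(s)\ge j_0c_0s^a$. Suppose $P_J(|K(B)|<n)\le\delta(\eta)/2$ for all connected $B$ of size $m$. Lemma 3.1 then applies with $h=\log(2/\delta(\eta))/n$, and gives
$$P_{(1+4\eta)J}(s\le|K(S)|\le n')\le\kappa^{-1}\exp\big(5hn'-\kappa\Phi(s)\big).\tag{2}$$

Take $\delta=\delta(\eta)/2$ and $\beta_0=1+4\eta$. With $n=n'=n_0$ and $s=|S|$, we get
$$P_{\beta_0J}(|K(S)|<n_0)\le Ce^{-c|S|^a},$$
where $C$ and $c$ do not depend on $n_0$. Put $b=a/4$ and
$$n_{i+1}=n_i^{1+a/2},\quad m_i=\lceil(\log n_i)^{1/3}\rceil,\quad \eta_i=(\log n_i)^{-b/7},\quad \beta_{i+1}=(1+4\eta_i)\beta_i.$$
For large $n_0$, all $\beta_i\le1+5\eta$. We prove by induction that, for all finite $S$,
$$P_{\beta_{i+1}J}(n_i\le|K(S)|<n_{i+1})\le\exp(-n_i^{a/2}).\tag{3}$$

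Assume (3) for the indices below $i$. In the monotone coupling, consider the first level $l$ at which $|K(S)|<n_l$ at parameter $\beta_l$. This gives
$$P_{\beta_iJ}(|K(S)|<n_i)\le Ce^{-c|S|^a}+\sum_{l:\,n_{l+1}>|S|}e^{-n_l^{a/2}}\le e^{-|S|^b}\tag{4}$$
for $|S|\ge s_0$, since the sum is at most $2\exp(-|S|^{a/3})$. Here $s_0$ depends on neither $i$ nor the large number $n_0$.

For large $n_0$ we have $m_i\ge s_0$ and $e^{-m_i^b}\le\delta(\eta_i)/2$. So (2) applies to $\beta_iJ$ with parameters $\eta_i,m_i,n_i$. Now
$$\kappa=n_i^{-o(1)},\qquad hn_{i+1}=n_i^{a/2+o(1)},\qquad \kappa\Phi(n_i)\ge n_i^{a-o(1)},$$
which proves (3).

Letting $i\to\infty$ in (4) gives $P_{(1+5\eta)J}(S\not\leftrightarrow\infty)\le e^{-|S|^b}$ for $|S|\ge s_0$. Finally, apply Lemma 3.1 with $h=0$ to the kernel $\frac{1+11\eta}{1+4\eta}J\ge(1+5\eta)J$. ∎

In any percolating model,
$$\sup_{|B|=m}P(B\not\leftrightarrow\infty)\to0\qquad(m\to\infty).\tag{5}$$
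Indeed, $B$ contains many far-apart vertices. Approximate the events $\{x\leftrightarrow\infty\}$ at these vertices by independent local events, and use the weak law of large numbers.

**Proof of Theorem 3.** Choose $\eta\le1$ with $\beta/(1+4\eta)>\beta_c$. By (5), Lemma 3.1 applies to $\beta J/(1+4\eta)$, with $h=0$ and $J^-$ the whole kernel. ∎

**Proof of Theorem 2, given Theorem 1.** For large $n$, the replacement of $G$ in Section 2 can be copied on $G_n$, using the short pairs with $J_n\ge j_0/2$. By (I3), the geometric hypotheses of Theorem 4 then hold uniformly in $n$.

Suppose $\theta(J)>0$. Then $J/(1+11\eta)$ percolates for some $\eta\in(0,\frac1{10}]$, by Theorem 1 or trivially if $\|J\|=\infty$. By (5), choose $m$ so that the last hypothesis of Theorem 4 holds strictly for this kernel, whatever $n_0$ is. Up to symmetry, that hypothesis involves finitely many events with finite witnesses. So it holds for $J_n/(1+11\eta)$ when $n$ is large. Thus
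$$\theta(J_n)\ge P_{J_n}(|K|\ge s)-Ce^{-c\sqrt s},$$
which is trivially true also when $\|J_n\|=\infty$. Let $n\to\infty$ and then $s\to\infty$ to get $\liminf\theta(J_n)\ge\theta(J)$. Applying this to $\beta J$ gives the bound on $\beta_c$.

If $\|J_n\|\to\|J\|<\infty$, then $P_{\beta J_n}(K=S)\to P_{\beta J}(K=S)$ for each finite $S$. Hence $\limsup\theta(\beta J_n)\le\theta(\beta J)$. By (I2), this also gives $\liminf\beta_c(J_n)\ge\beta_c(J)$. ∎

For $\beta>\beta_c$ the choice of $\eta$ is immediate. So the statements about $\beta_c$ use neither Theorem 1 nor (I1).

## 4. Theorem 1 for polynomial growth

Let $G$ have polynomial growth of degree at least 2, with $\|J\|<\infty$ and $\theta(J)>0$. We show that $\beta J$ percolates for some $\beta<1$.

As in [MT, O], we look for two independent directions in which the cluster can be steered. The new difficulty is that the cluster may leave every box by an edge far longer than the box.

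### 4.1 Moves

The group in (I3) has a torsion-free nilpotent subgroup of finite index. This subgroup acts freely on the blocks. It is not cyclic, so it maps onto $\mathbb Z^2$.

We obtain a subgroup $\Gamma_0\le\Gamma$ with finitely many vertex orbits, a surjection $\varphi:\Gamma_0\to\mathbb Z^2$, and a Lipschitz map $\pi:V\to\mathbb Z^2$ with $\pi(o)=0$ and $\pi(\gamma v)=\varphi(\gamma)+\pi(v)$. For every $v\in V$ and $z\in\mathbb Z^2$, some $\gamma\in\Gamma_0$ satisfies
$$\pi(\gamma o)=\pi(v)+z,\qquad \mathrm{dist}(v,\gamma o)\le C_\pi(1+|z|).\tag{6}$$

Limits in $n$ are taken along a fixed nonprincipal ultrafilter. An event is *likely* if its probability tends to 1. By Harris's inequality, if a union of boundedly many increasing events is likely, then one of them is.

By (I4), we can choose $R_n\ge n$ so that the following event $\mathcal U_n$ is likely: all finite clusters meeting $B_n$ lie in $B_{R_n}$, and all other vertices of $B_n$ are connected inside $B_{R_n}$. Choose $\rho_n\ge nR_n$ so that, for all $v$,
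$$|B_{R_n}|\sum_{u:\,|\pi(u)-\pi(v)|\ge\sqrt{\rho_n}}J(v,u)\le1.\tag{7}$$

A *coordinate* is a sequence of linear functionals on $\mathbb R^2$ of norm $O(1/\rho_n)$, viewed as functions on $V$ through $\pi$. A *chart* is a pair $(x,y)$ of linearly independent coordinates. In a chart we identify planar sets with their preimages in $V$. Note that $B_{R_n}$ shrinks to the origin. Write $Q(w,L)=\{|x|\le w,\ |y|\le L\}$, and write $v+D$ for the translate of $D$ by the position of $v$.

A *move* is a pair $(D,T)$ of fixed planar sets such that $B_n\leftrightarrow T$ inside $D$ is likely. We require $D$ to be a bounded neighbourhood of 0, and $T$ to be bounded away from 0. By $\mathcal U_n$ and (6), every move satisfies, uniformly in $v$,
$$P(B_r(v)\not\leftrightarrow v+T\text{ inside }v+D)\le P(B_{r-C_\pi}\not\leftrightarrow\infty)+o(1),\tag{8}$$
$$P(v\leftrightarrow v+T\text{ inside }v+D)\ge c_1.\tag{9}$$
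Here $r$ is fixed, and $c_1>0$ depends only on the model.

A point is a *target* if, for some $D$, all its small neighbourhoods $T$ give moves $(D,T)$. If $(D,T)$ is a move and $T$ is compact, a finite covering argument shows that $T$ contains a target.

### 4.2 Long edges

**Lemma 4.1.** Let $x,y$ be coordinates, where $x=0$ is allowed. Let $\Lambda\ge4$ be a power of 2. Suppose it is likely that the cluster of $B_n$ inside $Q(1,1)$ is incident to an open edge with $|\Delta x|\le2$ and $|\Delta y|\ge\Lambda^2$. Then there are $w\ge1$ and $H\ge\Lambda^2$, depending on $n$, such that:

(a) $B_n\leftrightarrow\{|y|\ge H/2\}$ inside $Q(3w,3H)$ is likely.

(b) If $\Lambda=256$ and $(Q(1,1),\{x\ge\frac1{20}\})$ is a move, then $B_n\leftrightarrow\{x\ge w/20\}$ inside $Q(41w,H/\Lambda)$ is likely.

*Proof.* If the long edges are spread over many scales, we spend a negligible fraction of them to enlarge the cluster until a single scale suffices.

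For a vertex in a $\Gamma_0$-orbit $O$, let $\nu_i$ be the total weight of its edges with $|\Delta x|\le2$ and $2^i\le|\Delta y|<2^{i+1}$. Put $\nu^O=\sum_{2^i\ge\Lambda^2}\nu_i$. If $K'$ is the cluster in the hypothesis, then $E\exp(-\sum_O\nu^O|K'\cap O|)\to0$. By Harris's inequality, there are an orbit $O$ and $M=M_n\to\infty$ such that $|K'\cap O|\ge2m_0$ is likely, where $m_0=M/\nu^O$. Fix this orbit.

Let $S$ be $B_n$ or a single vertex. Let $X_j(S)$ count the vertices of $O$ connected to $S$ inside the box $Q(w_j,L_j)$ centred at $S$. Here $w_0=1$, $w_{j+1}=2w_j+2$ and $L_0=\Lambda$; the later $L_j$ are defined below. By (7), $|B_{R_n}|\le m_0$. So, as in (9), $P(X_0(v)\ge m_0)\ge c_1$ for every $v$.

We may assume that $c=c_1/8$ is the reciprocal of an integer. Set
$$A=\lfloor M^{1/3}\rfloor,\qquad \ell_j=2A^{2^j}/c,\qquad m_{j+1}=c\ell_jm_j.$$
Then $\ell_j/m_j$ halves at each step.

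*Choice of scales.* At step $j$, if some $i$ with $2^i\ge\Lambda L_j$ has $m_j\nu_i\ge A$, stop and put $k=j$, $H=2^i$ and $w=w_k$.

Otherwise, starting from length $\Lambda L_j$, greedily form $\ell_j$ blocks of consecutive indices. Each block has total weight in $[1/m_j,(1+A)/m_j]$, and two indices are skipped between blocks. If $i$ is the last index used, put $L_{j+1}=2^{i+2}$.

The lengths in $[\Lambda L_j,\Lambda L_{j+1})$ carry weight at most $5A\ell_j/m_j$. Summed over $j$, this is at most $20A^2\nu^O/(cM)=o(\nu^O)$. So the blocks can always be formed, and weight at least $\nu^O/2$ always remains beyond $\Lambda L_j$. Since $L_j$ at least doubles and $\nu^O<\infty$, the procedure stops.

*Growth.* Let $j<k$, and condition on the cluster defining $X_j(S)$, with $X_j(S)\ge m_j$. Each block independently supplies an open edge out of this cluster with probability at least $\frac12$. Choose one landing point for each block that does. The boxes $Q(w_j,L_j)$ around these points have $y$-ranges disjoint from each other and from the original box. They all lie in the next box around $S$.

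Suppose $P(X_j(v)\ge m_j)\ge c_1/2$ for all $v$. Then the number of landing points with $X_j\ge m_j$ dominates $\mathrm{Bin}(\ell_j,2c)$. So $X_{j+1}(S)\ge m_{j+1}$ except with conditional probability $\exp(-A^{2^j}/2)$. These errors sum to $o(1)$. By induction, uniformly in $j\le k$,
$$P(X_j(v)\ge m_j)\ge c_1/2,\qquad P(X_j(B_n)\ge m_j)\ge1-o(1).$$
Given $X_k(B_n)\ge m_k$, an edge of scale $H$ leaves the cluster with probability at least $1-e^{-A}$. Since $L_k\le H/\Lambda$, this proves (a).

For $k=0$, (b) is the assumption. For $k\ge1$, put $s=40w_k$, so that $s\le120\cdot2^k\le L_{k-1}$. By (9) and (I1), each $v$ is connected to $\{x\ge x(v)+2w_k\}$ inside $v+Q(s,s)$ with probability at least $c_1^s$.

It is likely that step $k-1$ produces at least $A^{2^{k-1}}$ landing points. Their boxes $Q(s,s)$ are disjoint and unexamined. Since
$$A^{2^{k-1}}c_1^s\ge(Ac_1^{240})^{2^{k-1}}\to\infty,$$
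it is likely that one of them makes this connection. This proves (b). ∎

### 4.3 Two directions

**Proposition 4.2.** Some chart has two linearly independent targets.

*Proof.* Let $\sigma_n\ge n\rho_n$ be large, as specified below. By uniqueness and (6), the infinite cluster is unbounded in $\pi_1$. So it is likely that the cluster of $B_n$ leaves $\{|\pi_1|\le\sigma_n\}$.

Either an exit edge of $\pi_1$-length below $16\sigma_n$ is likely, or Lemma 4.1(a) applies with $x=0$, $y=\pi_1/\sigma_n$ and $\Lambda=4$. In both cases, rescaling and choosing a sign gives a multiple $x$ of $\pi_1$, of norm at most $1/\sigma_n$, such that
$$P\big(B_n\leftrightarrow\{x\ge\tfrac1{20}\}\text{ inside }\{|x|\le1\}\big)\ge1-\varepsilon_n,\qquad 0<\varepsilon_n\to0.\tag{10}$$

Put $y_s=\pi_2-s\pi_1$. Call $(s,H)$ *admissible* if this connection occurs inside $\{|x|\le1,\ |y_s|\le H\}$ with probability at least $1-\sqrt{\varepsilon_n}$. Admissible pairs exist by monotone convergence.

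*Case 1: some pair with $H=\rho_n\|y_s\|$ is admissible.* Use the chart $(x,y_s/H)$. There is a target in $[\frac1{20},1]\times[-1,1]$.

By (6), every vertex of $Q(1,1)$ is within graph distance $C\rho_n$ of $T=[-2,2]\times[100,101]$. The open graph is locally finite. So we can choose $\sigma_n$ so large that the cluster of $B_n$ in $Q(1,1)$ is likely to exceed any size prescribed in terms of $\rho_n$. By Lemma 2.1, there is then a move to $T$. The two targets have determinant at least $5-2>0$.

*Case 2: all admissible pairs have $H>\rho_n\|y_s\|$.* Choose one whose $H$ is less than twice the infimum. In the chart $(x,y_s/H)$ there is a target $u\in[\frac1{20},1]\times[-1,1]$. Pass to the chart $(x,y)$, where
$$y=\tfrac1{21}\big(y_s/H-(u_2/u_1)x\big).$$
The target is now $(u_1,0)$, and $(Q(1,1),\{x\ge\frac1{20}\})$ is a move.

The box $Q(1,\frac1{42})$ corresponds to a pair $(s',H/2)$, which is not admissible. By (10) and Harris's inequality, with probability at least $1-\sqrt{\varepsilon_n}$ the cluster of $B_n$ inside this box has an open edge to $\{|x|\le1,\ |y|>\frac1{42}\}$.

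If such an edge with $|\Delta y|<256^2$ is likely, there is a target with $y\ne0$, and we are done. Otherwise Lemma 4.1 applies with $\Lambda=256$. Divide $x$ and $y$ by the $w$ and $H$ that it provides. We get targets in
$$[\tfrac1{20},41]\times[-\tfrac1{256},\tfrac1{256}]\qquad\text{and}\qquad[-3,3]\times\{\tfrac12\le|y|\le3\}.$$
Their determinant has modulus at least $\frac1{40}-\frac3{256}>0$. ∎

### 4.4 Renormalisation

This step adapts [KN]; see [P] for a long-range version of the next lemma.

**Lemma 4.3.** For all $\varepsilon>0$ and $r$ there is $\delta>0$ with the following property. Consider any independent percolation on $V$, and sets $S,A,T$ with $S\cap A^r=\emptyset$. Suppose the $G$-edges inside $A^r$ have weight at least $j_0/2$, and each vertex of $A^r$ has total weight at most $\|J\|$. If
$$P(S\leftrightarrow A)\ge1-\delta\qquad\text{and}\qquad P(B_r(a)\leftrightarrow T)\ge1-\varepsilon^2\ \text{ for all }a\in A,$$
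then $P(S\leftrightarrow T)\ge1-4\varepsilon$.

*Proof.* Explore the cluster of $S$ off $A^r$. Let $w_z\le\|J\|$ be its total weight to $z\in A^r$. Let $Z$ be the set of those $z$ joined to it by an open edge. Then $Ee^{-\sum w_z}\le\delta$. For some $c\in(0,1]$ depending on $\|J\|$,
$$E2^{-|Z|}\le Ee^{-c\sum w_z}\le\delta^c.$$
So for small $\delta$, except with probability $\varepsilon/2$, we can choose any prescribed number of points $z_i\in Z$ lying in disjoint balls $B_r(a_i)$, with $a_i\in A$.

These choices are independent of the configuration $\mathcal F$ inside $A^r$. Call $z_i$ a *seed* if all $G$-edges of its ball are open. Call a vertex $z$ *good* if $P(z\leftrightarrow T\mid\mathcal F)\ge1-\varepsilon$. By Harris's and Markov's inequalities,
$$P(z_i\text{ is a seed and not good})\le\varepsilon P(z_i\text{ is a seed}).$$
Let $\mu$ be the expected number of seeds. By Chebyshev's and Markov's inequalities, there is a good seed except with probability $4/\mu+2\varepsilon$. Take $\mu\ge8/\varepsilon$, and apply (I1) given $\mathcal F$ to the set of good vertices. ∎

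Apply a fixed linear map to the chart of Proposition 4.2, so that the targets are $\lambda(2,-1)$ and $\lambda(-1,2)$. Take $\lambda>0$ so small that the targets and their domains lie within distance $\frac1{10}$ of 0. From now on, use only edges of length at most 1 in this chart.

By Lemma 4.3 and (8), any fixed finite sequence of these two moves composes to a move. A broken line with directions in the cone of the targets stays within $\frac15$ of such a sequence of steps.

Choose constants in the following order:

1. $\varepsilon$, so that $1-9\varepsilon$ is supercritical for oriented site percolation on $\mathbb N^2$;
2. $r$, so that $P(B_{r-C_\pi}\not\leftrightarrow\infty)<\varepsilon^2/2$;
3. $\delta$, from Lemma 4.3;
4. an integer $I\ge2/(\varepsilon\delta)$, and $L=100I$.

Apply (8) to the finitely many sequences of steps needed for lines of length at most $3L$. There are finitely many orbits, and connections have finite witnesses. So we can fix a large $n$ and $\beta\in(\frac12,1)$ such that the following holds under $P_{\beta J}$.

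> **(M)** Take any vertex $v$, and any broken line from $v$ of length at most $3L$ with directions in the cone. With probability at least $1-\varepsilon^2$, the ball $B_r(v)$ is connected, within distance $\frac12$ of the line, to within distance $\frac12$ of its endpoint.

For $z\in\mathbb N^2$ and $i\in\{1,2\}$, use coordinates centred at $Lz$, with $t$ along $e_i$ and $u$ transverse. Define the *stub*, *front* and *tail*
$$Z(\tau)=\{-1\le t\le\tau,\ |u|\le1\},$$
$$F(j)=\{10j+5<t\le10j+6,\ |u|\le1\},$$
$$Y(j)=\{10j<t\le L+2,\ |u|\le2\}.$$

Let $S=B_r$. We process sites in order of $z_1+z_2$, starting at 0, and declare some of them good. Any other site is processed once if it has a good parent $z-e_i$. At each time we have revealed exactly the pairs inside some vertex set $W$, initially empty.

A site $z\ne0$ being processed inherits from one good parent a front $F$ and a tail $Y$, with $Y\cap W=\emptyset$ and
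$$P(S\leftrightarrow F\text{ inside }W\cup Y\mid\text{past})\ge1-\delta.\tag{11}$$
For $z=0$ put $Y=\emptyset$.

Fix an outgoing direction $i$. Apply (M) to the lines from $F$ through $Lz$ to $Lz+(L/3+1)e_i$. Their $\frac12$-neighbourhoods lie in $Y\cup Z(L/2)$, which is disjoint from $W$. By Lemma 4.3, with conditional probability at least $1-4\varepsilon$, the set $S$ reaches the part $t\ge L/3$ of the stub inside $W\cup Y\cup Z(L/2)$. For $z=0$ this is just (M).

Steps have length at most 1, so this event implies all the nested events
$$X_j=\{S\leftrightarrow F(j)\text{ inside }W\cup Y\cup Z(10j+6)\},\qquad X_0\supset\dots\supset X_I.$$
Choose $j\ge1$ with $P(X_{j-1}\setminus X_j\mid\text{past})\le1/I$. Reveal the pairs inside $W\cup Y\cup Z(10j)$. This determines $X_{j-1}$. By Markov's inequality, except with probability $4\varepsilon+1/(\delta I)$, the event $X_{j-1}$ holds and $X_j$ has new conditional probability at least $1-\delta$.

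Do this for both directions, choosing both indices before revealing anything. Add $Y$ and the two revealed stubs to $W$. Call $z$ good if both directions succeed. In that case (11) holds for its children, with $F(j)$ and $Y(j)$. Regions revealed for other sites avoid these tails, so (11) persists until it is used.

Each processed site is good with conditional probability at least $1-9\varepsilon$. So with positive probability infinitely many sites are good, and then $S\leftrightarrow\infty$. Thus $\beta J$ percolates. This proves Theorem 1 for polynomial growth. ∎

## 5. Theorem 1 for superpolynomial growth

Suppose $\theta_0=\theta(\beta_cJ)>0$. There are arbitrarily large $n$, and $\beta\in(\beta_c/2,\beta_c)$ depending on $n$, such that under $P=P_{\beta J}$,
$$P(|K|\ge n)\ge\frac{\theta_0}4,\qquad P(n\le|K|<2n)\ge\frac{\theta_0}{8(\log_2n)^2}.\tag{12}$$
Indeed, take a large power of two $n_0$, and $\beta$ with $P(|K|\ge n_0)\ge\theta_0/2$. The dyadic ranges with $n\ge n_0$ that satisfy the first inequality carry mass at least $\theta_0/4$. So one of them satisfies the second.

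We show that (12) is impossible for large $n$.

### 5.1 The nonunimodular case

Let $e^{\ell(v)}$ be the modular function of $\Gamma$, normalised by $\ell(o)=0$. The mass-transport principle [LP, §8.2] gives $\sum_vP(o\leftrightarrow v)e^{\ell(v)}=E|K|$.

Put $q(t)=P(o\leftrightarrow\{\ell\ge t\})$. For any $\beta<\beta_c$, (I1) and (I2) give
$$q(t)^m\le q(mt)\le e^{-mt}E|K|<\infty.$$
Hence $q(t)\le e^{-t}$, and this extends to $\beta_c$ by left-continuity (compare [H2]).

Every vertex with $\ell\ge0$ is within distance $O(1+t)$ of $\{\ell\ge t\}$. By Lemma 2.1, $K\cap\{\ell\ge0\}$ is therefore almost surely finite at $\beta_c$.

The *top* of a finite cluster is its vertex of largest $\ell$, with ties broken by i.i.d. labels. By the above, monotonicity and (12), with probability at least $\theta_0/8$ we have $|K|\ge n$ and the top of $K$ lies in a fixed ball. So every vertex is the top of a cluster of size at least $n$ with probability at least some $c'>0$, independent of $n$.

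Nonunimodularity makes $G$ nonamenable [LP, §8.2]. Choose $R$ with $c'|S^R|\ge2|S|$ for all finite $S$. At most $|S|$ clusters meet $S$. So, in expectation, at least $|S|$ vertices of $S^R$ lie in clusters of size at least $n$ that avoid $S$. Opening geodesics towards $S$ and using Harris's inequality gives
$$\sum_{y\notin S}J(S,y)\,P(|K(\{y\})|\ge n\text{ off }S)\ge c|S|.$$

Let $\mathcal A=\{|K|\ge2n\}$. Conditioning on $K=S$ with $n\le|S|<2n$, we obtain
$$\sum_eJ(e)P(e\text{ is closed and pivotal for }\mathcal A)\ge cn/(\log n)^2.$$
On the other hand, $\mathcal A$ is decided by reading the edges at no more than $2n$ vertices. With $p_e=1-e^{-\beta J(e)}$, the left side equals
$$E\Big[1_{\mathcal A}\sum_{e\text{ read}}J(e)\frac{\omega_e-p_e}{p_e}\Big]\le\sqrt{2n\|J\|/\beta},$$
by Cauchy–Schwarz. This is a contradiction.

### 5.2 The unimodular case

We follow the bisection strategy of [O]. The entropy estimate there has a constant of order $1/p$, which degenerates for long-range weights. We need a version that is uniform in $p$.

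Consider Bernoulli($p$) percolation on a finite multigraph, with $p\le\frac12$ and $q=1-p$. The *search* from $z$ to a set $B$ is depth first. On reaching a vertex, it pushes that vertex's unqueried edges to unreached vertices onto a stack, in a fixed order. It pops edges, querying those whose head is still unreached. It stops on reaching $B$ or emptying the stack.

When $e$ is queried, let $d_e$ be the conditional probability of $z\leftrightarrow B$ given the earlier queries and $e$ open, minus the same with $e$ closed.

**(I6)** [O, §3.3]. Let $\mathcal W=\sum qd_e$, summed over the queried edges that are open and pivotal for $z\leftrightarrow B$. Then $E\mathcal W\le1$ and $E\mathcal W^2\le3$.

Write $D(\cdot\|\cdot)$ for relative entropy, and $d(a\|p)$ for its Bernoulli form.

**Lemma 5.1.** Let $\mu$ be a law under which $K(T_1),\dots,K(T_m)$ are disjoint. Let $\mu_j$ and $P_j$ be the laws, under $\mu$ and $P$, of $K(T_j)$ together with the states of its incident edges. Then
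$$\sum_jD(\mu_j\|P_j)\le16D(\mu\|P).$$

*Proof.* Explore each $K(T_j)$ edge by edge. Given a history $h$ of exploration $j$, let $a$ be the $\mu$-probability that the next edge is open. Let $c$ be the probability that it also touches another $K(T_i)$, in which case it is closed. By the chain rule, $D(\mu_j\|P_j)=\sum_h\mu(h)\,d(a\|p)$.

Now run the explorations in the order of independent uniform priorities, never reading an edge twice. Suppose $j$ has priority $t$. The edge after $h$ is unread with probability $s=1-tc$, and is unread and open with probability $a$. The chain rule and convexity give
$$D(\mu\|P)\ge\sum_{j,h}\mu(h)\int_0^1s\,d(a/s\,\|\,p)\,dt.$$

If $a\ge p$, the integrand decreases in $s$, so it is at least $d(a\|p)$. If $a<p$, it is at least $(sp-a)^2/2p$. Since $\int_0^1(u-tv)^2dt\ge u^2/4$, the integral is then at least $(p-a)^2/8p\ge d(a\|p)/16$. ∎

Add ghost edges as in Section 3. Let $\tau(u,v)$ be the probability that $u$ and $v$ lie in distinct green clusters.

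**Proposition 5.2.** For every $\vartheta>0$ there is $c>0$ such that the following holds in every finite weighted graph with a ghost. If each of $v_0,\dots,v_{2^k}$ lies in a green cluster with probability at least $\vartheta$, then
$$\max_i\tau(v_i,v_{i+1})\ge c^{k+1}\tau(v_0,v_{2^k})^{67}.$$

*Proof.* Approximating the weights by parallel edges, we may work in the Bernoulli setting above. Put $z_{-1}=v_0$ and $z_0=v_{2^k}$. Reveal their clusters, and continue if they are distinct and green.

*Bisection.* We arrange the revealed clusters in a forest whose roots are the green ones. We maintain a dyadic interval of indices whose two endpoints lie in different trees. At step $j=1,\dots,k$, let $z_j$ be the vertex at its midpoint.

If the cluster $C_j$ of $z_j$ is new, run the search from $z_j$ to $\{g\}\cup\{z_i:i<j\}$, and then reveal all of $C_j$. Let $U$ be the running sum of $pd_e$ over queried edges leading to previously revealed clusters. These edges are known to be closed, and all other queried edges are fresh.

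Let $h$ be the probability that the search succeeds, conditioned only on its own queries. Given the previously revealed clusters, $h+U$ is a martingale starting from at least $\vartheta$. Stop it when $U\ge\vartheta/2$; it is then bounded by 2. It follows that with probability at least $\vartheta/4$, either $C_j$ is green or $U\ge\vartheta/2$.

If $C_j$ is green, make it a root. If it is not green and $U\ge\vartheta/2$, choose its parent with probability proportional to that cluster's contribution to $U$. Otherwise give up. Then pass to a half-interval whose endpoints lie in different trees.

With probability at least $\tau(v_0,v_{2^k})(\vartheta/4)^k$, we end with some $v_i,v_{i+1}$ in different trees. Record $i$, which determines all the $z_j$. Also record the two chains from the clusters of $v_i$ and $v_{i+1}$ to their roots, naming each cluster by the step that revealed it. There are at most $2^k3^{k+2}$ possible records.

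Fix a record. Let $\mathcal E$ be the event that the clusters in its chains are distinct, the roots are green, the searches from the non-roots fail, and $v_i,v_{i+1}$ lie in the two end clusters. Below, $j$ ranges over the non-roots of the chains. Let $U_j$ be the sum of $pd_e$ over the edges from $C_j$ to its recorded parent, and put $u_j=\min(1,U_j)$.

That parent is chosen with probability at most $2u_j/\vartheta$. So for some record,
$$Z:=E\Big[1_{\mathcal E}\prod_ju_j\Big]\ge c^{k+1}\tau(v_0,v_{2^k}).\tag{13}$$

*Surgery.* For an edge $e$ from $C_j$ to its parent, let $W_e=\sum qd_f$, summed over the bridges $f$ of $C_j$ that separate $z_j$ from $e$. Summing over these $e$, put
$$\widetilde U_j=\sum_e\frac{pd_e}{(1+W_e)^2},\qquad F_j=1+\sum_epd_e(1+W_e).$$
The sums are empty if the search succeeds. We claim that
$$E\Big[1_{\mathcal E}\prod_j\widetilde U_j\Big]\le2^k\tau(v_i,v_{i+1}).\tag{14}$$

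Expand the product and open the chosen edges. This turns each factor $p$ into $q$, and places $v_i,v_{i+1}$ in distinct green clusters. It remains to bound the total weight of the preimages of a given configuration.

Start with the end cluster $C_j$ of a chain. Its chosen edge is one of the bridges $f_1,f_2,\dots$ that separate $z_j$ from the marked vertex of the root, listed in order from $z_j$. The search is unchanged until that edge is queried, so the numbers $a_l=qd_{f_l}\le1$ can be read from the new configuration. The possible choices have total weight at most
$$\sum_l\frac{a_l}{(1+a_1+\dots+a_{l-1})^2}\le2.$$
Close the chosen edge and repeat with the parent. This proves (14).

*Entropy.* Opening $e$ makes both $e$ and the bridges counted in $W_e$ open and pivotal. So (I6) gives $EF_j\le1+E[\mathcal W+\mathcal W^2]\le5$. Jensen's inequality gives $\widetilde U_j\ge u_j^3/F_j^2$.

Let $\mu$ have density $1_{\mathcal E}\prod_ju_j/Z$. Since
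$$0\le D(\mu\|P)=E_\mu\sum_j\log u_j-\log Z,$$
we have $D(\mu\|P)\le-\log Z$ and $E_\mu\sum_j\log u_j\ge\log Z$.

Each $F_j$ depends only on $C_j$, its parent and their incident edges. Taking alternate links of the chains splits these pairs into two families of disjoint pairs. Lemma 5.1 and the entropy inequality $E_\mu\log F_j\le D(\mu_j\|P_j)+\log EF_j$ give
$$E_\mu\sum_j\log F_j\le-32\log Z+k\log5.$$
By Jensen's inequality, the left side of (14) is at least
$$Z\,E_\mu\prod_j(u_j/F_j)^2\ge Z^{67}25^{-k}.$$
Together with (13), this proves the proposition. ∎

Now take $n$ and $\beta$ as in (12). Let $k$ be least such that $B=B_{2^k}$ has at least $n^3$ vertices. By (I3), $k=o(\log n)$.

Let $X$ count the vertices of $B$ in clusters of size at least $n$. Opening an edge changes $X$ by at most $2n$. A vertex can be affected only by edges leaving its cluster, and only when that cluster has fewer than $n$ vertices. So the Efron–Stein inequality gives $\operatorname{Var}X\le2\beta\|J\|n^2|B|$. Hence $X\ge\theta_0|B|/8$ except with probability $O(1/n)$.

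By (12), there is therefore $v\in B$ such that $o$ and $v$ lie in distinct clusters of size at least $n$ with probability at least $c/(\log n)^2$.

Add a ghost of weight $1/n$. Join $o$ to $v$ by a path $v_0,\dots,v_{2^k}$, repeating vertices if necessary. Apply Proposition 5.2 with $\vartheta=\theta_0/8$ in growing finite subgraphs. All clusters are finite, so the probabilities converge. We obtain an edge $uu'$ of $G$ with
$$\tau(u,u')\ge n^{-o(1)}.$$
But a cluster with fewer than $\sqrt n$ vertices is green with probability at most $n^{-1/2}$. So (I5) gives $\tau(u,u')=O(n^{-1/4})$. This contradiction completes the proof of Theorem 1, and hence of Theorem 2. ∎
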